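\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newenvironment{proof}[1][Proof]{\par\noindent{\em #1.--\ }}{\hfill$\square$\par\medskip}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title{Frobenius's and Kummer's approaches to the order of a Galois group: short certificates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\em 2020 Math. Subj. Class.: 11R32, 11R34, 11Y16, 11Y40, 20B05, 68Q15}

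\section{Introduction}

Let $f\in\Q[X]$ be a polynomial of degree $n\ge2$, let $M$ be its splitting field, and let
$$G:=\Gal(f)=\Gal(M/\Q).$$
We study the complexity of computing $\#G=[M:\Q]$. This integer has only $O(n\log n)$ digits, although $M$ is usually far too large to be written down.

Landau \cite{Landau} computes $G$ in time polynomial in the input length and in $\#G$. No polynomial time algorithm is known for $G$ or for its order; see Lenstra's survey \cite{Lenstra}. Solvability \cite{LM} and nilpotence \cite{AK06} can be tested in polynomial time, but these tests do not yield the order.

The best complexity class bounds that we know of are due to Arvind and Kurur \cite{AK03}. They assume the Riemann Hypothesis for Dedekind zeta functions (GRH). They compute $\#G$ with a $\#{\bf P}$ oracle, and they approximate it with random bits and an {\bf NP} oracle. When $G$ is solvable, the latter resources give them the exact value. Their work leaves open whether the exact order of an arbitrary Galois group can be computed within the polynomial hierarchy. Even for solvable groups, it gives no evidence against {\bf NP}--hardness. We settle both points under the same hypothesis.

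Our conventions on the input are the following:
\begin{itemize}
\item[$i)$] The polynomial $f$ is monic and square--free, with integer coefficients. The general case reduces to this one in polynomial time.
\item[$ii)$] It is given by the list of all its coefficients, written in binary.
\item[$iii)$] A quantity is {\em small} if it is bounded by a fixed polynomial in the bit length of $f$. An object is {\em short} if its bit length is small.
\end{itemize}

\begin{theorem}[Divisibility Certificates]\label{th:np}
There is a deterministic polynomial time verifier, reading a polynomial $f$, a positive integer $\nu$ in binary and a certificate, with the following properties.
\begin{itemize}
\item[$a)$] If the verifier accepts, then $\nu$ divides $\#\Gal(f)$. This does not depend on GRH.
\item[$b)$] Assume GRH. If $\nu$ divides $\#\Gal(f)$, then some short certificate is accepted.
\end{itemize}
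\end{theorem}

Recall that {\bf AM} is the class of languages having public coin interactive proofs with a bounded number of rounds.

\begin{theorem}[Exact Order]\label{th:main}
Assume GRH. Then
$$\{(f,\nu)\;:\;\#\Gal(f)\ge\nu\}\ \in\ {\bf NP}\cap{\bf coAM}.$$
In particular, $\#\Gal(f)$ can be computed for every $f$ in deterministic polynomial time with an {\bf NP} oracle. If computing it is {\bf NP}--hard under polynomial time Turing reductions, then the polynomial hierarchy collapses to its second level.
\end{theorem}

The proofs use the classification of the finite simple groups. We obtain neither a polynomial time algorithm nor generators of $G$. The argument has three parts:

\begin{enumerate}
\item Frobenius's approach to the order.

We cut $G$ into elementary abelian and semisimple layers on which Frobenius elements can be evaluated. A few primes then certify the size of each semisimple layer.

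\item Kummer's approach to the order.

We certify the dimension of an abelian layer by the rank of a matrix of power residue symbols. This is the main new step. It avoids matching the roots of $f$ modulo different primes.

\item Application: the exact degree and the comparison of splitting fields.

Once a divisor of $\#G$ is certified, one rough count of primes shows that it equals $\#G$.
\end{enumerate}

\section{Frobenius's approach to the order}

Write $\cG:=\Gal(\overline\Q/\Q)$, and let $d_E$ be the discriminant of a number field $E$. If $E$ has degree $e$ and is unramified at the primes not dividing an integer $\Delta\ge2$, then Hensel's bound on the different (cf. \cite[\S1]{Serre}) gives
\begin{equation}\label{eq:disc}
\log|d_E|\le e\,(1+\log_2e)\log\Delta .
\end{equation}
We use GRH only through the next statement, due to Lagarias and Odlyzko \cite{LO}, in the form of \cite[Th\'eor\`eme 4]{Serre}.

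\begin{theorem}[Effective Chebotarev]\label{th:cheb}
Assume GRH. Let $E/\Q$ be Galois of degree $e$, and let $C$ be a conjugacy class of its group. For $x\ge2$, the number of unramified primes $q\le x$ with Frobenius class $C$ is
$$\frac{\#C}{e}\Bigl({\rm Li}(x)+O\bigl(\sqrt x\,(\log|d_E|+e\log x)\bigr)\Bigr),$$
with an absolute implied constant.
\end{theorem}

Taking $\log x$ to be a large enough polynomial in the input length, and using (\ref{eq:disc}), we obtain the following.

\begin{corollary}\label{cor:primes}
Assume GRH. Let $E/\Q$ be Galois, with $\log[E:\Q]$ small, and unramified outside the divisors of a short integer $\Delta\ge2$. Then every element of $\Gal(E/\Q)$ is a Frobenius element at some short prime $q\nmid\Delta$.
\end{corollary}

We next describe what a verifier learns from one prime. Let $F\in\Z[X]$ be a monic square--free multiple of $f$, with root set $\Omega\subset\overline\Q$. The {\em colour} of a triple in $\Omega^3$ is its $\cG$--orbit. Points and pairs are coloured as triples with repeated entries. We denote by $\Gamma$ the group of all permutations of $\Omega$ that preserve every colour. A subset of $\Omega$ is {\em stable} if it is a union of $\cG$--orbits.

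The colours can be computed. Choose a positive integer $t\le2(\#\Omega)^6+1$ for which $u(a,b,c):=a+tb+t^2c$ is injective on $\Omega^3$. The polynomial
$$F_3(X):=\prod_{(a,b,c)\in\Omega^3}\bigl(X-u(a,b,c)\bigr)\in\Z[X]$$
is obtained by resultants and factored in polynomial time \cite{LLL}. Its irreducible factors correspond to the colours.

Let $q\nmid\disc F_3$ be a prime, and let $\F$ be a finite field of characteristic $q$ over which $F$ splits. We colour a triple of roots in $\F$ by the unique factor of $F_3$ that vanishes at its $u$--value. Any ring homomorphism $\iota$ from the algebraic integers to $\overline\F$ restricts to a colour preserving bijection from $\Omega$ to these roots. Every certificate will list the roots of $F$ modulo one such prime with $\F=\F_q$, and we identify $\Omega$ with this list by a fixed $\iota$. So the verifier knows $\Omega$ as a coloured set. It is given generators for neither $G$ nor $\Gamma$.

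\begin{definition}
We call $F$ an {\em enlargement} of $f$ if $\Omega$ is partitioned into stable sets $\Omega_0,\Omega_1,\ldots$ such that:
\begin{itemize}
\item $\Omega_0$ is the root set of $f$;
\item for $i\ge1$ and distinct $z,z'\in\Omega_i$, there are $a,b\in\Omega_0\cup\cdots\cup\Omega_{i-1}$ for which $(z,a,b)$ and $(z',a,b)$ have different colours.
\end{itemize}
\end{definition}

Given the partition, these conditions are checked in polynomial time. By induction on $i$, an element of $\cG$ that fixes $\Omega_0$ pointwise fixes $\Omega$ pointwise. Hence an enlargement has splitting field $M$, and $G\le\Gamma$. From now on $F$ is an enlargement.

\begin{definition}
A {\em witness} for a permutation $\sigma$ of $\Omega$ consists of a prime $q\nmid\disc F_3$, a finite field $\F$ of characteristic $q$ over which $F$ splits, and a colour preserving bijection $\varphi$ from $\Omega$ to the roots of $F$ in $\F$, such that
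$$\varphi(\sigma\omega)=\varphi(\omega)^q\qquad\mbox{for all }\omega\in\Omega.$$
\end{definition}

A witness is checked in polynomial time, primality being tested by \cite{AKS}.

\begin{lemma}\label{lem:witness}
\begin{itemize}
\item[$a)$] Let $(q,\F,\varphi)$ be a witness for $\sigma$. Choose $\iota$ as above, and $\tau\in\cG$ with $\iota(\tau a)=\iota(a)^q$ for all algebraic integers $a$. Then $\varphi=\iota\circ\gamma$ for some $\gamma\in\Gamma$, and $\gamma\sigma\gamma^{-1}=\tau|_\Omega\in G$.
\item[$b)$] If $\sigma$ has a witness and $\omega,\omega'\in\Omega$, then $\gamma'\sigma\gamma'^{-1}\in G$ for some $\gamma'\in\Gamma$ fixing $\omega$ and $\omega'$.
\item[$c)$] Assume GRH, and let $F$ be short. Then every element of $G$ of prime power order has a short witness.
\end{itemize}
\end{lemma}

\begin{proof}
For $a)$, put $\gamma:=(\iota|_\Omega)^{-1}\circ\varphi$. For $b)$, the pairs $(\omega,\omega')$ and $(\gamma\omega,\gamma\omega')$ have the same colour. So some $g\in G$ maps the second to the first, and we take $\gamma':=g\gamma$.

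For $c)$, apply Corollary~\ref{cor:primes} to $M$, with $\disc F_3$ dividing $\Delta$, and take $\varphi=\iota|_\Omega$. The order $e$ of a permutation of prime power order is the length of its longest cycle. Thus $e\le\#\Omega$, and we may take $\F=\F_{q^e}$.
\end{proof}

We now cut $G$ into pieces. Towers of block systems were used for Galois groups in \cite{LM} and \cite{AK03}. Enlarging a permutation domain so as to expose a normal series is a familiar device in permutation group algorithms (cf. \cite{BLS}). Here the pieces must be recognizable from the colours alone.

\begin{definition}
A {\em layer} is a homomorphism $\theta$ whose domain $\dom\theta$ and kernel are normal subgroups of $\Gamma$. It is {\em linear} if there are a prime $\ell\le\#\Omega$ and a stable set $Y\neq\emptyset$, fixed pointwise by $\dom\theta$, such that $\theta$ takes values in $\F_\ell^Y$ and
\begin{equation}\label{eq:equiv}
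\theta(\gamma g\gamma^{-1})_{\gamma y}=\theta(g)_y\qquad(\gamma\in\Gamma,\ g\in\dom\theta,\ y\in Y).
\end{equation}
\end{definition}

For a sequence of layers $\theta_1,\theta_2,\ldots$ we put
$$N_j:=\dom\theta_j\cap\ker\theta_1\cap\cdots\cap\ker\theta_{j-1}.$$
These are normal subgroups of $\Gamma$, and $N_{j+1}\le N_j\cap\ker\theta_j$. Therefore
\begin{equation}\label{eq:product}
\prod_j\#\theta_j(G\cap N_j)\quad\mbox{divides}\quad\#G .
\end{equation}

The verifier admits two descriptions of layers. Each can be checked in polynomial time. Each allows it to decide whether a given element of $\Gamma$ lies in $\dom\theta$, and to evaluate $\theta$ there.

\medskip
\noindent{\em First description: affine layers.} We are given $\ell$ and $Y$. For each $y\in Y$ we are given a non--empty set $Z_y\subseteq\Omega$ and a map $\delta_y:Z_y^2\to\F_\ell$ with
$$\delta_y(a,b)+\delta_y(b,c)=\delta_y(a,c).$$
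We require that the relation $a\in Z_y$ depend only on the colour of $(y,a)$, and that $\delta_y(a,b)$ depend only on the colour of $(y,a,b)$. On the pointwise stabilizer of $Y$ in $\Gamma$ we define
$$\theta(g)_y:=\delta_y(a,ga),\qquad a\in Z_y.$$
This does not depend on $a$, because $\delta_y(ga,gb)=\delta_y(a,b)$. It is a homomorphism, because $\delta_y(a,gha)=\delta_y(a,ha)+\delta_y(ha,gha)$. The condition on colours gives (\ref{eq:equiv}).

\medskip
\noindent{\em Second description: bundles.} This one handles a non--abelian simple group $T$ together with its outer automorphisms. We identify $T$ with its group of inner automorphisms, and write $\mu(T)$ for its least faithful permutation degree.

\begin{lemma}\label{lem:simple}
There is an absolute constant $c$ with the following property. For every non--abelian finite simple group $T$, the group $A:=\Aut(T)$ has a normal subgroup $R\ge T$, and subsets $\cK\subseteq\cS\subseteq R$ invariant under conjugation by $A$, such that:
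\begin{itemize}
\item $A/R$ is nilpotent;
\item $\cS$ meets every coset of $T$ in $R$, and $\#\cS\le\mu(T)^c$;
\item $\cK$ is a non--empty set of elements of $T$ of prime order.
\end{itemize}
\end{lemma}

\begin{proof}
The facts used here are in \cite[Chapters 2 and 5]{KL}. Suppose first that $T$ is sporadic, alternating of degree at most $6$, exceptional of Lie type, or classical of dimension at most $8$. Then $\#A\le\mu(T)^c$. Indeed, for the groups of Lie type over $\F_q$ in this list we have $\#A\le q^{O(1)}$, and $\mu(T)\ge(q-1)/2$ with finitely many exceptions. We take $R=\cS=A$, and for $\cK$ the involutions of $T$.

For the remaining alternating groups we take $R=T$, and for $\cK=\cS$ the $3$--cycles.

Finally, let $T$ be classical of dimension $d\ge9$ over $\F_q$ (over $\F_{q^2}$ in the unitary case). Then $\mu(T)\ge q^{d/2}$. According to the type of $T$, let $\widetilde R$ be $GL_d$, $GU_d$, $Sp_d$, or the derived group of the orthogonal group. Let $R$ be its image in $A$. The quotient $A/R$ is abelian, or the direct product of a dihedral group of order $8$ and a cyclic group.

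Let $\cS$ be the image of $\{g\in\widetilde R:{\rm rank}(g-1)\le2\}$. It has at most $q^{8d}$ elements. It is invariant because $A$ is induced by semilinear maps, together with the inverse transpose in the linear case. In the linear and unitary cases, the matrices ${\rm diag}(\xi,1,\ldots,1)$ attain every determinant, using an orthonormal basis for $GU_d$. In the other cases $R=T$. So $\cS$ meets every coset. For $\cK$ we take the $A$--class of a long root element.
\end{proof}

The group $A/T$ is solvable. Choose a series of normal subgroups of $A$,
$$A=A_0>A_1>\cdots>A_h=T,$$
which passes through $R$ and cannot be refined. Each $A_j/A_{j+1}$ is an elementary abelian $\ell_j$--group. The factors above $R$ are central and of prime order. Let $\Lambda_j$ be the set of non--zero homomorphisms $A_j/A_{j+1}\to\F_{\ell_j}$. The {\em model} of $T$ is the $A$--set
$$D:=\cS\sqcup\Lambda_0\sqcup\cdots\sqcup\Lambda_{h-1},$$
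equipped with the following $A$--invariant relations:
\begin{itemize}
\item the subsets $\cK$, $\cS$ and $\Lambda_j$;
\item the set of triples $(s,s',ss's^{-1})$ with $s,s'\in\cS$;
\item for each factor above $R$, every singleton in $\Lambda_j$;
\item for each factor below $R$ and each $v\in\F_{\ell_j}$, the set of pairs $(\lambda,s)\in\Lambda_j\times(\cS\cap A_j)$ with $\lambda(s)=v$.
\end{itemize}
Since $\cK$ generates $T$, the group $A$ acts faithfully on $\cK$. Thus $\ell_j\le\#\cK$ and $\#\Lambda_j\le\#\cS$, and $\#D$ is polynomial in $\mu(T)$.

\begin{lemma}\label{lem:model}
Every permutation of $D$ that preserves these relations is induced by a unique element of $A$.
\end{lemma}

\begin{proof}
Let $\alpha$ be such a permutation, and write $\bar s$ for the permutation of $\cK$ induced by $s\in A$. On $\cK$ we have $\alpha\bar s\alpha^{-1}=\overline{\alpha(s)}$ for all $s\in\cS$. So $\alpha$ normalizes $\bar T=\langle\bar\kappa:\kappa\in\cK\rangle$. After composing with an element of $A=\Aut(T)$, we may assume that it centralizes $\bar T$. By faithfulness, the same identity then shows that $\alpha$ fixes $\cK$ pointwise, and next that it fixes $\cS$ pointwise. Above $R$, every point of $\Lambda_j$ is fixed because it is marked. Below $R$, it is fixed because $\cS\cap A_j$ maps onto $A_j/A_{j+1}$.
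\end{proof}

A model is given to the verifier through generators for $A$, $R$ and the $A_j$ as permutation groups, and the lists $\cK$ and $\cS$. The verifier checks the conditions on the series and on the lists by the standard algorithms for permutation groups \cite{Seress}. It needs only that the factors be elementary abelian, and central of prime order above $R$; it may ignore the bound on $\#\cS$. It tests the simplicity of $T$ by \cite{Luks}.

To confirm that $A=\Aut(T)$, it checks that $A$ acts faithfully on $\cK$ and that $\#A=\#\Aut(T)$. The last number can be read from $\#T$ and the tables in \cite[\S5.1]{KL}. Indeed, the only non--isomorphic simple groups of equal order are one pair of order $20160$, which is treated by exhaustion, and the pairs $B_d(q),C_d(q)$ with $q$ odd and $d\ge3$, whose automorphism groups have equal orders \cite{KLST}.

A {\em bundle} consists of a model $D$, a non--empty stable set $I$, and injections $e_i:D\to\Omega$, $i\in I$, with disjoint images. We require that the set of pairs $(i,e_i(d))$ be a union of colours. We require the same of $\bigcup_ie_i(\rho)$, for every relation $\rho$ of $D$. By Lemma~\ref{lem:model}, each $\gamma\in\Gamma$ then has components
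$$\gamma_i:=e_{\gamma i}^{-1}\circ\gamma\circ e_i\in A\qquad(i\in I).$$
If $g$ fixes $i$, then $(\gamma g\gamma^{-1})_{\gamma i}=\gamma_ig_i\gamma_i^{-1}$. Hence, for $0\le j\le h$, the elements $g\in\Gamma$ that fix $I$ pointwise and have all $g_i\in A_j$ form a normal subgroup. On it we define a layer as follows.
\begin{itemize}
\item For $j<h$, put $Y:=\bigcup_ie_i(\Lambda_j)$ and $\theta(g)_{e_i(\lambda)}:=\lambda(g_i)$. This layer is linear, since $A_j$ acts trivially on $\Lambda_j$ and the conjugation formula gives (\ref{eq:equiv}).
\item For $j=h$, put $\theta(g):=(g_i)_{i\in I}\in T^I$. We call this layer {\em semisimple}.
\end{itemize}

\begin{theorem}[Decomposition into Layers]\label{th:layers}
Every $f$ has a short enlargement $F$ and a short sequence of layers, described as above, for which the product in (\ref{eq:product}) equals $\#G$. In each bundle used, $I$ is a single $G$--orbit, and the stabilizer in $G$ of $i\in I$ induces a subgroup of $A$ containing $T$.
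\end{theorem}

\begin{proof}
We first build $\Omega$ as an abstract $G$--set, by adjoining sets to the root set $\Omega_0$ of $f$. Note that a $G$--invariant relation of arity at most three is a union of colours. The {\em current group} is the set of elements of $G$ lying in the kernels of all layers chosen so far. Each new layer will contain the current group in its domain. It is then enough to make the current group trivial.

We describe a recursive procedure. Its input is a $G$--map $Z\to B$ of transitive $G$--sets, with $Z\subseteq\Omega$, such that the current group fixes $B$ pointwise. When it ends, the current group fixes $Z$ pointwise. We call it on the map from each orbit in $\Omega_0$ to a point. Let $m$ be the size of the fibres $Z_b$, and let $P_b$ be the group induced on $Z_b$ by the stabilizer of $b$. If $m=1$, there is nothing to do. Otherwise there are three cases (cf. \cite[\S4.3]{DM}).

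\smallskip
{\em The group $P_b$ is imprimitive.} Factor the map as $Z\to Z'\to B$, with neither map bijective. Adjoin $Z'$, whose points are distinguished by their fibres in $Z$. Call the procedure on $Z'\to B$, and then on $Z\to Z'$.

\smallskip
{\em The group $P_b$ is primitive with abelian socle.} The socle is a vector space over some $\F_\ell$, and it acts regularly on $Z_b$. Adjoin the set $Y$ of pairs $(b,\lambda)$, where $\lambda$ is a non--zero linear form on the socle of $P_b$. Its points are distinguished by the functions
$$\delta_{(b,\lambda)}(z,z'):=\lambda(z'-z),\qquad z,z'\in Z_b.$$
Call the procedure on the map from each orbit of $Y$ to $B$. Then append the affine layer defined by these functions. Its kernel fixes $Z$ pointwise.

\smallskip
{\em The group $P_b$ is primitive with non--abelian socle.} The socle is a product of $s$ non--abelian simple groups, and its centralizer in $P_b$ is trivial. We have $s<m$, because $2^s$ divides $m!$. Consider the pairs $(b,T')$, where $T'$ is a simple factor of the socle of $P_b$. For each $G$--orbit $I$ of such pairs, choose a point $(b,T)$ of $I$. Its stabilizer $H$ maps to $A=\Aut(T)$, and the image contains $T$. The induced $G$--set $G\times_HD$ lies over $I$, and a choice of coset representatives makes it a bundle. Its model is small because $\mu(T)\le m$.

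We adjoin $I$ and this set in four stages.
\begin{itemize}
\item The points $e_i(\kappa)$, $\kappa\in\cK$. They are distinct permutations of fibres of $Z\to B$, so they are distinguished by their graphs.
\item The points of $I$. They are distinguished by the sets $e_i(\cK)$.
\item The other points of the $e_i(\cS)$. They are distinguished by their actions on the $e_i(\cK)$.
\item The points of the $e_i(\Lambda_j)$. They are distinguished by $i$ and the remaining relations of the model.
\end{itemize}
Call the procedure on $I\to B$, and append the layers of the bundle for $j=0,\ldots,h$. When all orbits $I$ have been treated, the current group centralizes the socle of every $P_b$. So it fixes $Z$ pointwise.

\smallskip
In each case, the fibre sizes of the recursive calls are less than $m$, and their sum is at most $m$. Hence there are at most $n^2$ calls in all. Also $\#Z\le n$ in every call. It follows that $\#\Omega$ is small and the layers are short.

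It remains to realize $\Omega$ by a short polynomial. Each adjoined orbit is the set of embeddings of a subfield $E\subseteq M$ of small degree $e$. By (\ref{eq:disc}), $\log|d_E|$ is small. Give the ring of integers of $E$ the maximum norm over all complex embeddings. Its successive minima are at least $1$, and their product is at most $|d_E|^{1/2}$ by Minkowski's second theorem. So $E$ has a $\Q$--basis of algebraic integers whose conjugates are bounded by $|d_E|^{1/2}$. Some combination of them with coefficients in $\{0,\ldots,e^2\}$ generates $E$, and its minimal polynomial is short. Adding small integers to these generators makes their minimal polynomials distinct and coprime to $f$. We let $F$ be their product with $f$.
\end{proof}

The semisimple layers can be certified at once. We use Scott's Lemma \cite[p.~328]{Scott}: a subgroup of $T^s$ that projects onto every factor is a direct product of diagonal copies of $T$, whose supports partition the coordinates.

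\begin{proposition}[Semisimple Layers]\label{prop:semisimple}
Let $\theta=\theta_j$ be semisimple, $N:=N_j$ and $H:=\theta(G\cap N)$.
\begin{itemize}
\item[$a)$] Let $i_1,\ldots,i_s\in I$ be distinct. Suppose that, for each $a\le s$ and $\kappa\in\cK$, some $\sigma\in N$ having a witness satisfies
$$\sigma_{i_a}=\kappa,\qquad\sigma_{i_b}=1\quad(b\ne a).$$
Then $H$ maps onto $T^s$.
\item[$b)$] Assume GRH, and take the layers of Theorem~\ref{th:layers}. Then $H\cong T^s$ for some $s\ge0$, and short data as in $a)$ exist for this $s$.
\end{itemize}
\end{proposition}

\begin{proof}
$a)$ Let $\sigma$ belong to $a$ and $\kappa$. By Lemma~\ref{lem:witness}\,$b)$, we can conjugate $\sigma$ into $G\cap N$ by an element of $\Gamma$ that fixes $i_a$ and $e_{i_a}(\kappa)$. The conjugate still has component $\kappa$ at $i_a$. Hence $H$ projects onto each chosen coordinate. For $b\neq a$, we can instead conjugate by an element that fixes $i_a$ and $i_b$. This gives an element of $H$ that is non--trivial at $i_a$ and trivial at $i_b$. By Scott's Lemma, $H$ projects onto $T^s$.

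$b)$ The projection of $H$ to the coordinate $i$ is normalized by the image of the stabilizer of $i$, hence by $T$. So it is $1$ or $T$. Since $I$ is one orbit, the same alternative holds for all $i$. By Scott's Lemma, $H$ projects isomorphically onto some $s\geq0$ coordinates. The elements of $T^s$ required in $a)$ have prime order, so they lift to elements of $G\cap N$ of prime power order. Now apply Lemma~\ref{lem:witness}\,$c)$.
\end{proof}

\section{Kummer's approach to the order}

Fix a linear layer $\theta=\theta_j$, with its prime $\ell$ and its set $Y$. We put
$$N:=N_j,\qquad m:=\#Y,\qquad V:=\F_\ell^Y,\qquad W:=\theta(G\cap N).$$
By (\ref{eq:equiv}), $W$ is a $G$--submodule of $V$. So is its orthogonal $W^\perp$ for the standard scalar product $\langle\cdot,\cdot\rangle$. We need to certify a lower bound for $\dim W$, and witnesses alone do not provide one directly.

\begin{example}
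{\rm Let $f(X)=g(X^2)$, with $g$ irreducible of degree $m$. The kernel of $\Gal(f)\to\Gal(g)$ is a binary code $W\subseteq\F_2^m$. A prime that splits $g$ exhibits a word of $W$, but only up to an unknown permutation of the coordinates, induced by $\Gamma$. This permutation varies with the prime and need not preserve $W$. So the rank of the exhibited words may exceed $\dim W$.}
\end{example}

The remedy is to pair each word with a vector of power residue symbols computed at the same prime. Both vectors undergo the same unknown permutation, so their scalar product is unaffected. Residue symbols at auxiliary primes were used by Adleman \cite{Adleman} to detect squares in the number field sieve. Here they measure the growth of a cohomology group as more primes are allowed to ramify.

Let $F_Y$ be the monic factor of $F$ with root set $Y$, and let $K:=\Q[X]/(F_Y)$. This is a product of number fields, and each $x\in K$ has values $x(y)$, $y\in Y$. Fix a primitive $\ell$--th root of unity $\zeta$. For an $\F_\ell[\cG]$--module $U$, let $U(1)$ be the same space with the action multiplied by the cyclotomic character. Kummer theory and Shapiro's Lemma give an isomorphism
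$$K^\times/K^{\times\ell}\longrightarrow H^1(\cG,V(1)),\qquad x\longmapsto c_x.$$
If $\tau\in\cG$ fixes $\zeta$ and every point of $Y$, then coboundaries vanish at $\tau$. The vector $c_x(\tau)\in V$ is then well defined, additive in $x$ and in $\tau$, and given by
\begin{equation}\label{eq:kummer}
\zeta^{c_x(\tau)_y}=\tau\bigl(\sqrt[\ell]{x(y)}\bigr)\big/\sqrt[\ell]{x(y)}.
\end{equation}

Let $\Delta:=\ell\,|\disc F|$, and let $\Sigma_0$ be the set of its prime divisors. For a finite set of primes $\Sigma\supseteq\Sigma_0$, let $\cG_\Sigma$ be the Galois group of the largest extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$. Let $K(\Sigma)\subseteq K^\times/K^{\times\ell}$ consist of the classes whose valuations at all primes not above $\Sigma$ are divisible by $\ell$. The isomorphism above restricts to
$$K(\Sigma)\cong H^1(\cG_\Sigma,V(1)).$$
We shall use two numbers that the verifier can compute:
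$$b:=(m+1)\lceil\log_2\Delta\rceil+2m,\qquad r:=3b+m+1 .$$

\begin{lemma}\label{lem:units}
Let ${\rm Cl}$ be the product of the class groups of the factors of $K$.
\begin{itemize}
\item[$a)$] Both $\dim{\rm Cl}/\ell{\rm Cl}$ and $\dim K(\Sigma_0)$ are at most $b$.
\item[$b)$] If $F$ and $\Sigma$ are short, then every class in $K(\Sigma)$ has a short representative in $\Z[X]/(F_Y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E$ be a factor of $K$, of degree $e$.

$a)$ Every ideal class of $E$ contains an integral ideal of norm at most $|d_E|^{1/2}$. The number of such ideals is at most $|d_E|\zeta_E(2)\le2^e|d_E|$. The product of the $d_E$ divides $\disc F$, so $\log_2\#{\rm Cl}\le m+\log_2\Delta$. The group $K(\Sigma_0)$ is an extension of the $\ell$--torsion of a quotient of ${\rm Cl}$ by the $\Sigma_0$--units modulo $\ell$--th powers. By the unit theorem, the latter space has dimension at most $m(\#\Sigma_0+1)$. Finally, $\#\Sigma_0\le\log_2\Delta$.

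$b)$ Write the component $x$ of a representative in $E$ as $(x)=\mathfrak a^\ell\mathfrak s$. Here $\mathfrak s$ is integral, supported above $\Sigma$, and has exponents less than $\ell$. So its norm ${\rm N}\mathfrak s$ is short. For each complex embedding $\psi$, put
$$t_\psi:=\bigl(|d_E|^{1/2}({\rm N}\mathfrak s)^{1/\ell}\bigr)^{1/e}\,|\psi x|^{-1/\ell}.$$
The product of the $t_\psi$ is $|d_E|^{1/2}/{\rm N}\mathfrak a$. By Minkowski's theorem, some non--zero $z\in\mathfrak a^{-1}$ has $|\psi z|\le t_\psi$ for all $\psi$. Then $xz^\ell$ is integral, and its conjugates are bounded by $(|d_E|^{\ell/2}{\rm N}\mathfrak s)^{1/e}$. Do this in every factor, and multiply by $(\disc F_Y)^\ell$. The result lies in $\Z[X]/(F_Y)$. Its coefficients are short by Lagrange interpolation at the roots of $F_Y$.
\end{proof}

The next bound holds for every quotient of $V$, although the field cut out by such a quotient may have exponential degree. It rests on Tate's global Euler characteristic formula \cite[Theorem I.5.1]{Milne}. For a finite $\F_\ell[\cG_{\Sigma_0}]$--module $U$, put $h^i(U):=\dim H^i(\cG_{\Sigma_0},U)$, and let $U^+$ be the subspace fixed by a complex conjugation. Since $\ell\in\Sigma_0$, the formula states that
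\begin{equation}\label{eq:tate}
h^0(U)-h^1(U)+h^2(U)=\dim U^+-\dim U .
\end{equation}

\begin{proposition}[Growth of Cohomology]\label{prop:growth}
Let $U$ be a $G$--submodule of $V$, and let $Q:=(V/U)(1)$. If $\Pi$ is a set of $r$ primes outside $\Sigma_0$, then
$$\dim H^1(\cG_{\Sigma_0\cup\Pi},Q)\le r\dim Q+2b+m .$$
\end{proposition}

\begin{proof}
Lemma~\ref{lem:units} gives $h^1(V(1))\le b$. From the long exact sequence of $0\to U(1)\to V(1)\to Q\to0$ we get
$$h^1(U(1))\le h^0(Q)+h^1(V(1))\le m+b.$$
By (\ref{eq:tate}), $h^2(U(1))\le h^1(U(1))$. The same exact sequence now gives
$$h^1(Q)\le h^1(V(1))+h^2(U(1))\le2b+m.$$
For $p\in\Pi$, an inertia group $I_p$ acts trivially on $Q$. Its maximal pro--$\ell$ quotient is procyclic, since $p\neq\ell$. Hence $\dim H^1(I_p,Q)\le\dim Q$. The classes in $H^1(\cG_{\Sigma_0\cup\Pi},Q)$ that vanish on these $r$ inertia groups are exactly those of $H^1(\cG_{\Sigma_0},Q)$.
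\end{proof}

\begin{definition}\label{def:residue}
Let $d\ge1$ and $k:=rd-b$. A {\em residue certificate for $d$} consists of:
\begin{itemize}
\item a set $\Pi$ of $r$ primes not dividing $\Delta$;
\item elements $x_1,\ldots,x_k\in\Z[X]/(F_Y)$ of non--zero norm, whose classes lie in $K(\Sigma_0\cup\Pi)$;
\item elements $\sigma_1,\ldots,\sigma_k\in N$ with witnesses $(q_a,\F_a,\varphi_a)$, where each $q_a\equiv1\pmod\ell$ divides none of these norms;
\item elements $\zeta_a\in\F_{q_a}^\times$ of order $\ell$, which define characters $\chi_a:\F_{q_a}^\times\to\F_\ell$ by $z^{(q_a-1)/\ell}=\zeta_a^{\chi_a(z)}$.
\end{itemize}
We require the following matrix over $\F_\ell$ to be invertible:
\begin{equation}\label{eq:matrix}
\Bigl(\ \sum_{y\in Y}\theta(\sigma_a)_y\ \chi_a\bigl(x_i(\varphi_a(y))\bigr)\Bigr)_{1\le a,i\le k}.
\end{equation}
\end{definition}

The matrix is defined because $\sigma_a$ fixes $Y$ pointwise, so that $\varphi_a(y)\in\F_{q_a}$. To make the condition on $x_i$ checkable, the certificate includes the prime factorization of its norm. For each prime factor $p\notin\Sigma_0\cup\Pi$, it also includes the factorization of $F_Y$ modulo $p$. The verifier lifts this factorization by Hensel's Lemma, to a precision exceeding the $p$--adic valuation of the norm. It then reads off the valuations of $x_i$ above $p$. The whole check takes polynomial time.

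\begin{theorem}[Linear Layers]\label{th:linear}
\begin{itemize}
\item[$a)$] If there is a residue certificate for $d$, then $\dim W\ge d$.
\item[$b)$] Assume GRH, and let $F$ be short. If $W\ne0$, then there is a short residue certificate for $d=\dim W$.
\end{itemize}
\end{theorem}

\begin{proof}
$a)$ Put $\Sigma:=\Sigma_0\cup\Pi$. Consider one row of (\ref{eq:matrix}), and drop the index $a$. Take $\iota$, $\gamma$ and $\tau$ as in Lemma~\ref{lem:witness}\,$a)$. Then $\tau|_\Omega=\gamma\sigma\gamma^{-1}$ lies in $G\cap N$. So $\tau$ fixes $Y$ pointwise, and $w:=\theta(\tau|_\Omega)$ lies in $W$. By (\ref{eq:equiv}), $w_{\gamma y}=\theta(\sigma)_y$. Also, $\tau$ fixes $\zeta$ because $q\equiv1\pmod\ell$.

Applying $\iota$ to (\ref{eq:kummer}) gives
$$\iota(\zeta)^{c_{x_i}(\tau)_y}=x_i(\iota y)^{(q-1)/\ell}.$$
Thus $\chi(x_i(\iota y))=\varepsilon\,c_{x_i}(\tau)_y$, with $\varepsilon\in\F_\ell^\times$ independent of $i$ and $y$. Since $\varphi=\iota\circ\gamma$, the $i$--th entry of the row is
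\begin{equation}\label{eq:row}
\sum_{y\in Y}w_{\gamma y}\,\chi\bigl(x_i(\iota\gamma y)\bigr)=\varepsilon\,\langle c_{x_i}(\tau),w\rangle .
\end{equation}
The unknown permutation $\gamma$ has disappeared. Because $w\in W$, the linear form $x\mapsto\langle c_x(\tau),w\rangle$ factors through the map
$$K(\Sigma)\longrightarrow H^1\bigl(\cG_\Sigma,(V/W^\perp)(1)\bigr).$$
This map is the same for all rows, and $\dim V/W^\perp=\dim W$. Proposition~\ref{prop:growth} therefore bounds the rank of the matrix:
$$rd-b\le r\dim W+2b+m.$$
Hence $r(d-\dim W)\le3b+m<r$, and so $d\le\dim W$.

\smallskip
$b)$ By Corollary~\ref{cor:primes}, applied with $\log x$ large enough in Theorem~\ref{th:cheb} to leave $r$ choices, there is a set $\Pi$ of $r$ short primes that do not divide $\Delta$ and split completely in $M$. Put $\Sigma:=\Sigma_0\cup\Pi$. The space $K(\Sigma)$ has dimension at most $b+rm$. By Lemma~\ref{lem:units}, it has a basis of short representatives $x_i\in\Z[X]/(F_Y)$.

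Let $E$ be the field generated over $M(\zeta)$ by the $\ell$--th roots of all the $x_i(y)$. It is Galois over $\Q$ and unramified at the primes outside $\Sigma$, and $\log[E:\Q]$ is small. Consider the group of those $\tau\in\Gal(E/\Q(\zeta))$ whose restriction to $\Omega$ lies in $N$, and let $P$ be a Sylow $\ell$--subgroup of it. We write $\theta(\tau)$ for $\theta(\tau|_\Omega)$. The group $P$ has two properties.
\begin{itemize}
\item It contains the normal $\ell$--subgroup $J:=\Gal(E/M(\zeta))$.
\item It satisfies $\theta(P)=W$. Indeed, $[\Q(\zeta):\Q]$ is prime to $\ell$, so the image of $P$ in $G\cap N$ has index prime to $\ell$.
\end{itemize}

For $\tau\in P$, define a linear form on $K(\Sigma)$ by
$$\Phi_\tau(x):=\langle c_x(\tau),\theta(\tau)\rangle.$$
We claim that these forms span a space of dimension at least $k=r\dim W-b$. Suppose that $x$ is annihilated by all of them. For $\beta\in J$ and $\tau\in P$ we have $\theta(\beta\tau)=\theta(\tau)$, and hence
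$$0=\Phi_{\beta\tau}(x)-\Phi_\tau(x)=\langle c_x(\beta),\theta(\tau)\rangle.$$
Thus $c_x(\beta)\in W^\perp$ for every $\beta\in J$.

For each $p\in\Pi$, fix an extension ${\rm ord}_p$ of the $p$--adic valuation to $\overline\Q$. It takes integer values on $M^\times$, and we put
$$v_p(x):=\bigl({\rm ord}_p\,x(y)\bmod\ell\bigr)_{y\in Y}\in V.$$
Choose an element $\beta$ of the corresponding inertia group that moves $\sqrt[\ell]p$. Its restriction to $E$ lies in $J$, since $M(\zeta)$ is unramified at $p$. It fixes the $\ell$--th roots of the elements of $M$ of valuation zero. So (\ref{eq:kummer}) shows that $c_x(\beta)$ equals $v_p(x)$ times a non--zero scalar. We conclude that $x$ lies in the kernel of the map
\begin{equation}\label{eq:val}
K(\Sigma)\longrightarrow(V/W^\perp)^\Pi,\qquad x\longmapsto(v_p(x))_{p\in\Pi}.
\end{equation}

Since each $p\in\Pi$ splits completely, the coordinates of $v_p$ are the valuations at the $m$ distinct primes of $K$ above $p$. So $V^\Pi$ is the group of ideals supported above $\Pi$, modulo $\ell$--th powers. An ideal of this kind whose class lies in $\ell{\rm Cl}$ has the form $(x)\mathfrak a^\ell$, with the class of $x$ in $K(\Sigma)$. By Lemma~\ref{lem:units}\,$a)$, the image of $K(\Sigma)$ in $V^\Pi$ therefore has codimension at most $b$. Hence (\ref{eq:val}) has rank at least $r\dim W-b$, which proves the claim.

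We may now choose $\tau_1,\ldots,\tau_k\in P$, and $k$ of the basis elements $x_i$, so that the matrix $(\Phi_{\tau_a}(x_i))$ is invertible. By Corollary~\ref{cor:primes} applied to $E$, each $\tau_a$ is a Frobenius element at a short prime $q_a\notin\Sigma$ that divides neither $\disc F_3$ nor the norm of any $x_i$. We have $q_a\equiv1\pmod\ell$ because $\tau_a$ fixes $\zeta$. The permutation $\sigma_a:=\tau_a|_\Omega$ has $\ell$--power order, so $q_a$ gives it a short witness, as in Lemma~\ref{lem:witness}\,$c)$. By (\ref{eq:row}), the matrix (\ref{eq:matrix}) is $(\Phi_{\tau_a}(x_i))$ with its rows multiplied by non--zero scalars.
\end{proof}

The two approaches together give the first main statement.

\medskip
\begin{proof}[Proof of Theorem~\ref{th:np}]
A certificate contains an enlargement $F$, its roots modulo a completely split prime not dividing $\disc F_3$, their partition, and a sequence of layers. To each layer $\theta_j$ it attaches a number $\nu_j$ of one of three kinds:
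\begin{itemize}
\item $\nu_j=1$, with no further data;
\item $\nu_j=\ell^d$ for a linear layer, with a residue certificate for $d$;
\item $\nu_j=(\#T)^s$ for a semisimple layer, with the data of Proposition~\ref{prop:semisimple}\,$a)$.
\end{itemize}
The verifier checks all these data, and accepts if $\nu$ divides $\prod_j\nu_j$.

If it accepts, then $\nu_j$ divides $\#\theta_j(G\cap N_j)$ for every $j$, by Proposition~\ref{prop:semisimple}\,$a)$ and Theorem~\ref{th:linear}\,$a)$. By (\ref{eq:product}), $\nu$ divides $\#G$.

Conversely, assume GRH. Take $F$ and the layers from Theorem~\ref{th:layers}, and a short split prime from Corollary~\ref{cor:primes}. Proposition~\ref{prop:semisimple}\,$b)$ and Theorem~\ref{th:linear}\,$b)$ provide short data with $\nu_j=\#\theta_j(G\cap N_j)$ for every $j$. Then $\prod_j\nu_j=\#G$.
\end{proof}

\section{Application: the exact degree and the comparison of splitting fields}

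The density of the primes that split $f$ completely is $1/\#G$. This is the basis of the algorithms of Arvind and Kurur \cite{AK03}. We bound the number of these primes from below with the protocol of Goldwasser and Sipser \cite{GS}, much as Koiran \cite{Koiran} did for the Nullstellensatz. For a set of strings of a given length, recognizable in polynomial time, and a fixed $\eta<1$, this {\bf AM} protocol accepts with high probability if the set has at least $t$ elements. It rejects with high probability if the set has at most $\eta t$ elements. A constant gap is enough here, because a proper multiple of a certified divisor is at least twice as large.

\medskip
\begin{proof}[Proof of Theorem~\ref{th:main}]
We have $\#G\ge\nu$ if and only if some $\nu_0$ with $\nu\le\nu_0\le n!$ divides $\#G$. By Theorem~\ref{th:np}, the language is in {\bf NP}.

Let $\mathcal P$ be the set of primes $p\le x$ with $p\nmid\disc f$ and $X^p\equiv X$ modulo $(p,f)$. Membership in $\mathcal P$ is decidable in polynomial time. We apply Theorem~\ref{th:cheb} to the trivial class of $G$, using (\ref{eq:disc}) and $\#G\le n!$. It shows that one can compute from $f$ a short integer $x$, and an integer $\xi$ approximating $x/\log x$, such that
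$$0.9\,\frac{\xi}{\#G}\le\#\mathcal P\le1.1\,\frac{\xi}{\#G}.$$

To prove that $\#G=\nu_0$, the prover first sends a certificate that $\nu_0$ divides $\#G$. The two parties then run the Goldwasser--Sipser protocol with $t=0.9\,\xi/\nu_0$. If $\#G=\nu_0$, then a short certificate exists and $\#\mathcal P\ge t$. If the certificate is accepted and $\#G\ne\nu_0$, then $\#G\ge2\nu_0$, and so
$$\#\mathcal P\le0.55\,\xi/\nu_0<\tfrac23\,t.$$
This protocol has a bounded number of rounds, so it defines a language in {\bf AM} \cite{Babai}. Letting the prover choose $\nu_0<\nu$ shows that the condition $\#G<\nu$ is in {\bf AM}.

Binary search in $[1,n!]$ computes $\#G$ with polynomially many queries to our language. By Sch\"oning's theorem \cite{Schoning}, an oracle in ${\bf NP}\cap{\bf coAM}$ does not enlarge the class $\Sigma_2^p$. A Turing reduction from satisfiability to the computation of $\#G$ would therefore give $\Sigma_3^p=\Sigma_2^p$.
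\end{proof}

The same protocol compares splitting fields without constructing them. It also yields more about $G$ than its order.

\begin{corollary}[Splitting Fields and Composition Factors]
Assume GRH. Given $f,g\in\Q[X]$, with splitting fields $M_f$ and $M_g$, each of the following questions is in ${\bf AM}\cap{\bf coAM}$:
\begin{enumerate}
\item whether $M_g\subseteq M_f$, and whether $M_g=M_f$;
\item whether $M_f\cap M_g$ has a given degree, and in particular whether the two fields are linearly disjoint;
\item whether a given simple group, specified by its standard name, has a given multiplicity among the composition factors of $\Gal(f)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The prover establishes the exact orders of $\Gal(f)$, $\Gal(g)$ and $\Gal(fg)$. They answer the first two questions either way, because
$$[M_f\cap M_g:\Q]=\frac{\#\Gal(f)\cdot\#\Gal(g)}{\#\Gal(fg)}.$$

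For the third question, run the protocol with $\nu_0=\prod_j\nu_j$. If this number is $\#G$, then $\#\theta_j(G\cap N_j)=\nu_j$ for every $j$, and equality holds in (\ref{eq:product}). So the groups $\theta_j(G\cap N_j)$ are the factors of a normal series of $G$. Each is trivial, or is the group $(\Z/\ell\Z)^d$ or $T^s$ displayed in the certificate. The name of the simple permutation group $T$ is found in polynomial time \cite{Kantor}.
\end{proof}

\end{document}
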